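\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^{d}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Cc}{C_{c}^{\infty}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Condensation of momentum for EPDiff]{Condensation of momentum for the fractional order EPDiff equation on $\mathbb{R}^{d}$}
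\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the large time behaviour of the geodesics of the right-invariant $H^{s}$-metric on the diffeomorphism group of $\Rd$, in the range $s>1+\frac d2$ where they exist globally. In every dimension, smooth solutions are shown to condense: their momentum shrinks exponentially fast to a moving point, and their velocity converges in the energy norm to an explicit singular soliton. Among the smooth momenta supported in a given ball, this happens on a set which is open and which is dense for every Sobolev norm weaker than the energy norm. We also prove the asymptotic stability of receding families of such solitons and, for $s<2+\frac d2$, the condensation of concentrated data of generic shape. As a consequence, high Sobolev norms of a generic smooth solution exceed any prescribed subexponential rate of growth.
\end{abstract}

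\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Since the work of Arnold~\cite{Arn1966} and of Ebin and Marsden~\cite{EM1970}, many equations of hydrodynamics have been studied as geodesic equations on groups of diffeomorphisms. For the right-invariant $H^{s}$-metric on the diffeomorphism group of $\Rd$ one obtains the \emph{EPDiff equation}
\begin{equation}\label{eq:EPDiff}
  m_{t}+\nabla_{u}m+(Du)^{t}m+(\dive u)\,m=0,\qquad m=(1-\Delta)^{s}u,
\end{equation}
for a velocity $u$ and its momentum $m$. It contains the Camassa--Holm equation ($d=s=1$) and it governs diffeomorphic image matching. Much is known about the lifespan of its solutions:
\begin{itemize}
 \item Bauer, Escher and Kolev~\cite{BEK2015} proved that they are global for all real $s>1+d/2$; see~\cite{MM2013} for integer orders;
 \item this was extended to closed manifolds in~\cite{BBCEK2020}, and to the order $s=3/2$ on the circle in~\cite{BKP2019};
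 \item below the threshold, breakdown of radial solutions was obtained in~\cite{LYZ2013,BPV2023,BPV2025,Frac2026}, in part for the homogeneous operator $(-\Delta)^{s}$.
\end{itemize}

Far less is known about what the global solutions do. Equation~\eqref{eq:EPDiff} has \emph{singular solutions}, whose momentum lives on points, curves or sheets. In simulations, singular momenta emerge spontaneously from smooth, spatially confined data~\cite{FH2001,HS2013}, an observation which motivated the work of Holm and Marsden~\cite{HM2005}. For the Camassa--Holm equation, the splitting into peakons was proved by Eckhardt and Teschl~\cite{ET2013} using integrability, and the asymptotic stability of peakons by Molinet~\cite{Mol2018}. In higher dimension, the closest results concern data which are already singular: Mumford and Michor~\cite{MM2013} and Cotter, Eldering, Holm, Jacobs and Meier~\cite{CEHJM2016} showed, for related kernels, that point particles can merge in infinite time into a particle which carries a derivative of the Dirac mass. We know of no published description of the final state of an open set of smooth solutions when $d\ge2$.

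This article gives such a description, in the whole range $s>1+d/2$ of~\cite{BEK2015}. Let $K$ be the Green's function of $(1-\Delta)^{s}$ and write $K(0)=K_{0}$ and $D^{2}K(0)=-kI$. Given $q_{0},P\in\Rd$ and a $d\times d$ matrix $\Pi_{0}$, we call \emph{jet soliton} the vector field
\begin{equation}\label{eq:soliton}
\begin{gathered}
  K(x-q(t))\,P-\Pi(t)\nabla K(x-q(t)),\\
  q(t)=q_{0}+tK_{0}P,\qquad \Pi(t)=e^{tk\Omega}\,\Pi_{0}\,e^{-tk\Omega},\qquad\Omega=\Pi_{0}-\Pi_{0}^{t}.
\end{gathered}
\end{equation}
Its momentum consists of a Dirac mass and its first derivatives; such momenta go back to~\cite{SNDP2013,CEHJM2016}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $d\ge1$, $s>1+d/2$, and let $B\subset\Rd$ be an open ball centred at the origin. There is a set $\cO\subset\Cc(B,\Rd)$ of initial momenta with the following properties.
\begin{enumerate}
 \item If $m_{0}\in\cO$, then the flow of $u$ shrinks $B$ to a moving point and $u(t)$ converges in $H^{s}$ to a jet soliton, both at an exponential rate. The norm $\norm{u(t)}_{H^{\sigma}}$ grows exponentially for every $\sigma>2s-1-d/2$.
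 \item $\cO$ is open in $\Cc(B,\Rd)$ for the $L^{1}$-norm.
 \item $\cO$ is dense in $\Cc(B,\Rd)$ for the $H^{\sigma}$-norm of the velocity, for every $\sigma<s$. In particular it is dense for the $C^{1}$-norm of the velocity.
 \item $\cO$ contains every non-zero radial momentum $-f(\abs x)x$ with $f\ge0$.
\end{enumerate}
\end{thm}

Parts (1) and (2) follow from an asymptotic stability theorem, which we prove for any number of receding solitons (Theorem~\ref{thm:stability}). The density rests on a virial identity, whose coefficient changes sign exactly at $s=1+d/2$. Above this order, energy stored at small scales makes the fluid contract. For $s<2+d/2$ the effect is strong enough to dispense with all assumptions of symmetry or sign.

\begin{thm}\label{thm:shape}
Let $1+d/2<s<2+d/2$. Consider the smooth profiles $M$, supported in the unit ball, whose moments of order zero and one vanish. For $M$ in an open and dense set of such profiles, and all small $\ell>0$, the solution with initial momentum $M(x/\ell)$ converges in $H^{s}$ to a jet soliton as $t\to+\infty$, and to another one as $t\to-\infty$.
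\end{thm}

Finally we obtain a counterpart of Yudovich's conjecture on the generic loss of smoothness of ideal flows; for the two-dimensional Euler equation see Alazard and Said~\cite{AS2026}.

\begin{thm}\label{thm:generic}
Let $s>1+d/2$ and $\sigma>2s-1-d/2$, and let $\omega>0$ be a function with $t^{-1}\log\omega(t)\to0$. For $u_{0}$ in a dense $G_{\delta}$ subset of $H^{\infty}(\Rd,\Rd)$,
\begin{equation*}
  \limsup_{t\to\infty}\ \norm{u(t)}_{H^{\sigma}}/\omega(t)=\infty .
\end{equation*}
\end{thm}

Since $\norm{u(t)}_{H^{2s}}$ grows at most exponentially, the class of rates $\omega$ is close to optimal for $\sigma\le2s$.

\begin{rem}
These results fall short of a soliton resolution for all data. The perturbation used in Theorem~\ref{thm:main}(3) has large energy, and we do not know whether density holds for $\sigma=s$. The fronts of codimension one seen in~\cite{HS2013} belong to the $H^{1}$-metric, which lies outside our range.
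\end{rem}

\paragraph{\textbf{Outline of the article.}}
Section~\ref{sec:EPDiff} collects the facts on the geodesic flow that we use. In Section~\ref{sec:jets} we derive the equations for the first moments of the momentum. Asymptotic stability is the subject of Section~\ref{sec:stability}, and the proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:density}. Theorems~\ref{thm:shape} and~\ref{thm:generic} are proved in Sections~\ref{sec:shape} and~\ref{sec:generic}. Two technical lemmas are proved in the appendices.

\section{The EPDiff equation}
\label{sec:EPDiff}

\subsection{Notation.}

Throughout, $s>1+d/2$ and
\begin{equation*}
  \gamma:=s-1-d/2>0 .
\end{equation*}
We put $\theta:=\gamma$ if $\gamma<1$, and fix any $\theta\in(0,1)$ otherwise, so that $H^{s}\subset C^{1,\theta}$. The norm of $H^{\sigma}(\Rd,\Rd)$ is
\begin{equation*}
  \norm{f}_{\sigma}^{2}=(2\pi)^{-d}\int(1+\abs\xi^{2})^{\sigma}\abs{\hat f}^{2}\,d\xi,\qquad \hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx .
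\end{equation*}
We write $Du=(\partial_{j}u_{i})$, and $\pair{m}{v}$ for the $L^{2}$-pairing. For matrices, $\Pi:Q=\tr(\Pi^{t}Q)$, $\abs\Pi^{2}=\Pi:\Pi$, and $\norm\Pi$ is the operator norm. The ball of radius $\rho$ centred at the origin is $B_{\rho}$.

\subsection{The geodesic flow.}

Let $\mathcal D^{s}$ be the group of orientation preserving $C^{1}$-diffeomorphisms $\ph$ of $\Rd$ with $\ph-\id\in H^{s}$.

\begin{thm}[Bauer, Escher and Kolev~\cite{BEK2015}]\label{thm:BEK}
The right-invariant $H^{s}$-metric is a smooth, strong and geodesically complete Riemannian metric on $\mathcal D^{s}$. For every $u_{0}\in H^{\infty}$, equation~\eqref{eq:EPDiff} has a unique solution $u\in C^{\infty}(\RR,H^{\infty})$, whose flow $\ph_{t}$ is the geodesic with initial data $(\id,u_{0})$.
\end{thm}

The energy $E=\norm u_{s}^{2}=\norm m_{-s}^{2}$ is conserved, hence $\norm{u}_{C^{1,\theta}}\lesssim\sqrt E$ for all time. The equation commutes with Euclidean motions, and $a\,m(at)$ is a solution for each $a\in\RR$ if $m(t)$ is. It says that the momentum is transported by the flow: for every smooth field $v$,
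\begin{align}
  \pair{m(t)}{v}&=\int m_{0}\cdot(D\ph_{t})^{-1}(v\circ\ph_{t})\,dy,\label{eq:transport}\\
  \frac{d}{dt}\pair{m}{v}&=\pair{m}{\partial_{t}v+Dv\,u-Du\,v}.\label{eq:weak}
\end{align}
We need continuous dependence on the data, uniformly on bounded sets of $H^{s}$. The following consequence of Theorem~\ref{thm:BEK} is proved in Appendix~\ref{app:uniform}.

\begin{lem}\label{lem:uniform}
Given $E_{0},T>0$, there are $C,\eta_{1}>0$ such that any two smooth solutions with $\norm{u_{0}}_{s}\le E_{0}$ and $\norm{\tilde u_{0}-u_{0}}_{s}\le\eta\le\eta_{1}$ satisfy
\begin{equation*}
  \sup_{0\le t\le T}\norm{\tilde u(t)-u(t)}_{C^{1}}\le C\eta^{\theta}.
\end{equation*}
\end{lem}

As $Du$ is uniformly H\"older continuous, the flows are then also close in $C^{1}$.

\subsection{The Green's function.}

We have $u=K*m$ with $\hat K=(1+\abs\xi^{2})^{-s}$, that is
\begin{equation*}
  K(x)=g(\abs x^{2})=\frac1{\Gamma(s)}\int_{0}^{\infty}a^{s-1}e^{-a}(4\pi a)^{-d/2}e^{-\abs x^{2}/4a}\,da .
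\end{equation*}
Thus $g'$ is negative and increasing. The function $K$ is smooth away from the origin, and each of its derivatives is $O(e^{-\abs x/2})$ at infinity. Moreover
\begin{equation}\label{eq:K-moments}
  \int(1+\abs\xi)^{2+\alpha}\hat K\,d\xi<\infty\quad\text{for }\alpha<2\gamma,\qquad (2\pi)^{-d}\int\xi_{i}\xi_{j}\hat K\,d\xi=k\delta_{ij}.
\end{equation}

\section{Jet solitons and the moment equations}
\label{sec:jets}

\subsection{The virial identity.}

The \emph{jet} $j=j[q,P,\Pi]\in H^{-s}$ is the distribution
\begin{equation*}
  \pair{j}{v}=P\cdot v(q)+\Pi:Dv(q).
\end{equation*}
Its Fourier transform is $e^{-iq\cdot\xi}(P-i\Pi\xi)$, and $K*j=K(\cdot-q)P-\Pi\nabla K(\cdot-q)$. Hence
\begin{equation}\label{eq:jet-values}
  (K*j)(q)=K_{0}P,\qquad D(K*j)(q)=k\Pi,\qquad \norm j_{-s}^{2}=K_{0}\abs P^{2}+k\abs\Pi^{2}.
\end{equation}
We always write $\Omega:=\Pi-\Pi^{t}$ and $\tau:=\tr\Pi$. Note that $[\Omega,\Pi]=\Pi\Pi^{t}-\Pi^{t}\Pi$ is symmetric and traceless.

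For a real matrix $Q$, let $T_{Q}$ be the symmetric bilinear form given by
\begin{equation*}
  T_{Q}(m,m):=(2\pi)^{-d}\int\Big\{\hat K\operatorname{Re}\big(\overline{\hat m}\cdot Q\hat m\big)+\tfrac12\dive_{\xi}\big(\hat KQ^{t}\xi\big)\abs{\hat m}^{2}\Big\}\,d\xi .
\end{equation*}
Its symbol is $O(\abs Q\hat K)$, so it is bounded on $H^{-s}$. The next lemma plays the role of the classical virial identities, such as the one in~\cite{Gla1977}.

\begin{lem}\label{lem:virial}
\begin{enumerate}
 \item If $m\in\Cc$, $u=K*m$ and $q\in\Rd$, then $\pair{m}{Qu-Du\,Q(x-q)}=T_{Q}(m,m)$.
 \item $T_{I}(m,m)=s\norm m_{-s-1}^{2}-\gamma\norm m_{-s}^{2}$, and $T_{Q}=0$ if $Q$ is skew-symmetric.
 \item $T_{Q}(j,j)=K_{0}\,P\cdot QP+k[\Omega,\Pi]:Q$ for $j=j[q,P,\Pi]$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $K$ is even, $\pair{m}{\partial_{i}K*m}=0$, so we may take $q=0$ in (1). By Plancherel's theorem,
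\begin{equation*}
  (2\pi)^{d}\pair{x_{l}m}{\partial_{i}u}=\tfrac12\int\xi_{i}\hat K\,\partial_{l}\abs{\hat m}^{2}\,d\xi=-\tfrac12\int\partial_{l}(\xi_{i}\hat K)\abs{\hat m}^{2}\,d\xi ,
\end{equation*}
which gives (1). For $Q=I$ the symbol is
\begin{equation*}
  \Big(1+\frac d2-\frac{s\abs\xi^{2}}{1+\abs\xi^{2}}\Big)\hat K=\Big(\frac{s}{1+\abs\xi^{2}}-\gamma\Big)\hat K,
\end{equation*}
and for skew $Q$ both terms in the integrand vanish. For a jet, the first term contributes $K_{0}P\cdot QP+k\,\Pi\Pi^{t}:Q$ by~\eqref{eq:K-moments}. In the second one $\abs{\hat\jmath}^{2}=\abs P^{2}+\abs{\Pi\xi}^{2}$, and an integration by parts gives $-k\,\Pi^{t}\Pi:Q$.
\end{proof}

\subsection{Packets of momentum.}

Let $U_{1},\dots,U_{N}$ be disjoint compact sets with base points $y_{i}\in U_{i}$, and let $m_{0}=\sum m_{0}^{i}$ with $m_{0}^{i}$ smooth and supported in $U_{i}$. Transporting $m_{0}^{i}$ by~\eqref{eq:transport} we obtain \emph{packets} $m^{i}(t)$. Each satisfies~\eqref{eq:weak}, and their sum is $m(t)$. To a packet we attach the following quantities, omitting the index $i$:
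\begin{gather*}
  q:=\ph_{t}(y_{i}),\qquad z:=x-q,\qquad L:=Du(q),\qquad F:=D\ph_{t}(y_{i}),\\
  P:=\int m^{i}\,dx,\qquad \Pi:=\int m^{i}\otimes z\,dx,\qquad j:=j[q,P,\Pi],\qquad n:=m^{i}-j,\\
  r:=\sup_{U_{i}}\abs{\ph_{t}-q},\qquad \mu_{\alpha}:=\int\abs z^{1+\alpha}\abs{m^{i}}\,dx,\qquad\mu:=\mu_{\theta}.
\end{gather*}
The \emph{remainder} $n$ annihilates affine fields. By Taylor's formula, for $0<\alpha<1$,
\begin{equation}\label{eq:taylor}
  \abs{\pair nv}\le\mu_{\alpha}\norm{v}_{C^{1,\alpha}},\qquad\text{and in particular}\qquad\norm n_{-s}\lesssim\mu .
\end{equation}

\begin{lem}[Moment equations]\label{lem:moments}
Assume that $\norm{m^{i}}_{-s}$ and $\norm{j_{i}}_{-s}$ are bounded by some constant. If $N=1$, then
\begin{equation}\label{eq:Pi-exact}
  P'=0,\qquad \Pi':Q=T_{Q}(m,m)-P\cdot Qu(q),
\end{equation}
and
\begin{equation}\label{eq:moments}
  \abs{P'}+\abs{q'-K_{0}P}+\abs{L-k\Pi}+\abs{\Pi'-k[\Omega,\Pi]}\lesssim\norm n_{-s}.
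\end{equation}
If $N>1$, all $r_{i}\le1$, and the $q_{i}$ are at mutual distances at least $R\ge5$, then~\eqref{eq:moments} holds for each packet with $e^{-R/2}$ added to the right-hand side.
\end{lem}

\begin{proof}
For $N=1$, take $v$ constant and then $v=Qz$ in~\eqref{eq:weak}, and use Lemma~\ref{lem:virial}(1). This gives~\eqref{eq:Pi-exact}. Inserting $m=j+n$, we get~\eqref{eq:moments} from~\eqref{eq:jet-values}, Lemma~\ref{lem:virial}(3) and $\norm{K*n}_{C^{1}}\lesssim\norm n_{-s}$.

For $N>1$, the additional terms come from the field $\sum_{l\ne i}K*m^{l}$. All derivatives of this field are $O(e^{-R/2})$ on the ball of radius $2$ around $q_{i}$. After multiplication by a cut-off function, it can therefore be paired with $m^{i}\in H^{-s}$ at this cost.
\end{proof}

Conjugating by the solution of $O'=k\Omega O$, which is orthogonal, we see that
\begin{equation}\label{eq:conjugate}
  \operatorname{dist}\big(\Pi(t),\{O\,\Pi(t_{0})\,O^{t}:O\in\mathrm O(d)\}\big)\le\int_{t_{0}}^{t}\abs{\Pi'-k[\Omega,\Pi]}\,dt' .
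\end{equation}

Let $\lambda^{-}(L)\le\lambda^{+}(L)$ be the extreme eigenvalues of the symmetric part of $L$. For $y\in U_{i}$, the vectors $\zeta=\ph_{t}(y)-q$ and $p=(D\ph_{t}(y))^{-t}m_{0}(y)$ satisfy $\zeta'=u(q+\zeta)-u(q)$ and $p'=-Du(q+\zeta)^{t}p$. Therefore
\begin{equation}\label{eq:particles}
\begin{aligned}
  (\log\abs\zeta)'&\le\lambda^{+}(L)+C\sqrt E\,r^{\theta},\\
  (\log\abs\zeta^{1+\theta}\abs p)'&\le(1+\theta)\lambda^{+}(L)-\lambda^{-}(L)+C\sqrt E\,r^{\theta}.
\end{aligned}
\end{equation}
Since $\mu=\int\abs\zeta^{1+\theta}\abs p\,dy$, these inequalities control $r$ and $\mu$.

\begin{rem}
If a jet is mollified at a scale tending to zero, then $r$ and $\mu$ tend to zero on bounded time intervals, by~\eqref{eq:particles}. By Lemma~\ref{lem:moments} the solutions converge in $H^{s}$ to~\eqref{eq:soliton}. Jet solitons are thus the velocities of geodesics of $\mathcal D^{s}$.
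\end{rem}

\subsection{Condensation.}

\begin{defn}\label{def:condense}
A solution \emph{condenses} on $U_{1},\dots,U_{N}$ if there are $N$ jet solitons, with distinct velocities, negative traces, centres $\bar q_{i}(t)$ and momenta $J_{i}(t)$, such that
\begin{equation*}
  \sup_{U_{i}}\abs{\ph_{t}-\bar q_{i}(t)}\le Ce^{-ct},\qquad \Big\lVert m(t)-\sum_{i}J_{i}(t)\Big\rVert_{-s}\longrightarrow0\qquad(t\to\infty)
\end{equation*}
for some $c,C>0$. It \emph{condenses exponentially} if the last norm is also $O(e^{-ct})$.
\end{defn}

\begin{lem}\label{lem:criterion}
Assume that the $q_{i}$ separate linearly in time and that, for each packet,
\begin{enumerate}
 \item $r$, $P'$, $q'-K_{0}P$ and $\Omega'$ decay exponentially;
 \item $\norm n_{-s}\to0$ and $\Pi'-k[\Omega,\Pi]$ is integrable;
 \item $\limsup\tau<0$.
\end{enumerate}
Then the solution condenses. It does so exponentially if the quantities in \textup{(2)} decay exponentially.
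\end{lem}

\begin{proof}
By (1), $P$, $q-tK_{0}P_{\infty}$ and $\Omega$ converge exponentially, to $P_{\infty}$, $q_{\infty}$ and $\Omega_{\infty}$ say. The matrix $\Pi$ is bounded by~\eqref{eq:conjugate}. So $e^{-tk\Omega_{\infty}}\Pi e^{tk\Omega_{\infty}}$ has an integrable derivative, and converges to a matrix $\Pi_{\infty}$ with $\Pi_{\infty}-\Pi_{\infty}^{t}=\Omega_{\infty}$. The soliton with parameters $q_{\infty},P_{\infty},\Pi_{\infty}$ has the required properties, because $j[q,P,\Pi]\in H^{-s}$ is linear in $(P,\Pi)$ and uniformly $\theta$-H\"older in $q$.
\end{proof}

\begin{lem}\label{lem:growth}
If a solution condenses and $\sigma>2s-1-d/2$, then $\norm{u(t)}_{\sigma}\ge e^{ct}$ for some $c>0$ and all large $t$.
\end{lem}

\begin{proof}
We may assume that $\sigma\le2s$. Let $\chi\in\Cc$ be equal to $1$ on $B_{1}$, and put $z=x-\bar q_{1}(t)$ and $\rho=Ce^{-ct}$ as in Definition~\ref{def:condense}. For large $t$, the fields $z\chi(z/\rho)$ and $z\chi(z)$ agree on the support of $m$. So $\pair{m}{z\chi(z/\rho)}$ tends to the trace of the first soliton, which is not zero. On the other hand,
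\begin{equation*}
  \abs{\pair{m}{z\chi(z/\rho)}}\le\norm u_{\sigma}\norm{z\chi(z/\rho)}_{2s-\sigma}\lesssim\norm u_{\sigma}\,\rho^{\sigma-(2s-1-d/2)}.\qedhere
\end{equation*}
\end{proof}

\section{Asymptotic stability}
\label{sec:stability}

\begin{defn}
A matrix $\Pi$ is \emph{stable} if $(1+\theta)\lambda^{+}(\Pi)<\lambda^{-}(\Pi)$.
\end{defn}

Stable matrices form an open cone which contains $-I$ and is invariant under orthogonal conjugation. They satisfy $\lambda^{+}(\Pi)<0$.

\begin{thm}[Stability of receding solitons]\label{thm:stability}
Let $P_{i}^{*}\in\Rd$, let $\Pi_{i}^{*}$ be stable matrices, $1\le i\le N$, and let $c_{*}>0$. There are $\delta,R>0$ with the following property. Assume that the initial packets satisfy
\begin{gather*}
  r_{i}+\mu_{i}+\abs{P_{i}-P_{i}^{*}}+\abs{\Pi_{i}-\Pi_{i}^{*}}<\delta,\\
  \abs{y_{i}-y_{l}+tK_{0}(P_{i}^{*}-P_{l}^{*})}\ge R+c_{*}t\qquad(t\ge0,\ i\ne l).
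\end{gather*}
Then the solution condenses exponentially. Moreover $\mu_{i}\to0$, and all limit points of $\Pi_{i}(t)$ are stable.
\end{thm}

\begin{proof}
Fix a small $\eps>0$. Let $[0,T)$ be the largest interval on which, for all $i\ne l$,
\begin{itemize}
 \item $r_{i}$, $\mu_{i}$ and $\abs{P_{i}-P_{i}^{*}}$ are less than $\eps$;
 \item $\Pi_{i}$ is at distance less than $\eps$ from the orthogonal conjugates of $\Pi_{i}^{*}$;
 \item $\abs{q_{i}-q_{l}}>(R+c_{*}t)/2$.
\end{itemize}
On this interval the norms $\norm{j_{i}}_{-s}$, $\norm{m^{i}}_{-s}$ and the energy are bounded in terms of the $P_{i}^{*}$ and $\Pi_{i}^{*}$, by~\eqref{eq:taylor}. Lemma~\ref{lem:moments} gives $L_{i}=k\Pi_{i}+O(\eps+e^{-R/4})$. If $\eps$ is small and $R$ is large, the right-hand sides in~\eqref{eq:particles} are therefore at most $-c<0$, and
\begin{equation*}
  r_{i}+\mu_{i}\le\delta e^{-ct}.
\end{equation*}
After decreasing $c$, the errors in Lemma~\ref{lem:moments} are $O(\delta'e^{-ct})$, where $\delta'=\delta+e^{-R/4}$. We integrate and use~\eqref{eq:conjugate}. It follows that $P_{i}-P_{i}^{*}=O(\delta')$, that $\Pi_{i}$ stays within $O(\delta')$ of the conjugates of $\Pi_{i}^{*}$, and that
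\begin{equation*}
  q_{i}(t)-y_{i}-tK_{0}P_{i}^{*}=O(\delta'(1+t)).
\end{equation*}
For small $\delta'$ this improves all the assumed bounds, so $T=\infty$. Since $[\Omega,\Pi]$ is symmetric, $\Omega'$ decays exponentially too, and Lemma~\ref{lem:criterion} applies.
\end{proof}

We can now define the set of Theorem~\ref{thm:main}. A momentum in $\Cc(B,\Rd)$ is regarded as a single packet, with $U=\overline B$ and base point $0$.

\begin{defn}
The set $\cO$ consists of all $m_{0}\in\Cc(B,\Rd)$ for which there is a sequence of positive times along which $r\to0$, $\mu\to0$, and $\Pi$ converges to a stable matrix.
\end{defn}

By the scaling symmetry, $\cO$ is invariant under multiplication by positive constants.

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts \textup{(1)}, \textup{(2)} and \textup{(4)}]
Let $m_{0}\in\cO$. As $P$ is constant, the hypothesis of Theorem~\ref{thm:stability} holds at some time $T$, with $N=1$ and $U=\ph_{T}(\overline B)$. This gives (1), in view of Lemma~\ref{lem:growth}. Since $L^{1}\subset H^{-s}$, Lemma~\ref{lem:uniform} and~\eqref{eq:transport} show that $r$, $\mu$, $P$ and $\Pi$ at time $T$ depend continuously on $m_{0}\in L^{1}$. So the hypothesis holds for nearby data as well. By the last assertion of Theorem~\ref{thm:stability} these data belong to $\cO$, which proves (2).

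For (4) we use a sign property of radial solutions, as in~\cite{LYZ2013,BPV2023}. By symmetry and~\eqref{eq:transport}, $m(t,x)=-f(t,\abs x)x$ with $f\ge0$ for all $t$. Thus $q=P=0$ and $\Pi=\tau I/d$, where $\tau=-\int f\abs x^{2}dx$. Let $y^{*}$ be the reflection of $y$ in the hyperplane $x^{\perp}$, so that $\abs{x-y^{*}}^{2}-\abs{x-y}^{2}=4x\cdot y$. As long as $m$ is supported in $\overline B$, we have for $x\in\overline B$
\begin{equation*}
  u(x)\cdot x=-\int_{x\cdot y>0}\big(K(x-y)-K(x-y^{*})\big)f\,(x\cdot y)\,dy\le-c\abs\tau\abs x^{2},
\end{equation*}
because $g'$ is negative and increasing. In particular $\overline B$ is forward invariant.

Next, $E=\pair mu\le\norm{Du}_{\infty}\abs\tau\lesssim\sqrt E\abs\tau$. Pairing $m$ with a cut-off of the field $x$ gives $\abs\tau\lesssim\sqrt E$. So $\tau$ stays in a compact subset of $(-\infty,0)$. Hence $r\to0$ and $\mu\le r^{\theta}\abs\tau\to0$, and $m_{0}\in\cO$.
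\end{proof}

\section{Density below the energy norm}
\label{sec:density}

We show that energy placed at a very small scale, where weak norms do not see it, turns into a sink which absorbs any given momentum.

Fix a non-zero radial field $M\in\Cc(B_{1},\Rd)$ which annihilates all polynomial fields of degree at most $\gamma+2$. A high power of $\Delta$ applied to a non-zero radial test field will do. For small $\ell$, put
\begin{equation*}
  h_{\ell}(x):=a_{\ell}\,\ell^{-d-1-\gamma}M(x/\ell),\qquad\text{with $a_{\ell}>0$ chosen so that }\norm{h_{\ell}}_{-s}=1 .
\end{equation*}
We have $\int\abs\xi^{-2s}\abs{\hat M}^{2}d\xi<\infty$. Rescaling $\xi$ and using dominated convergence, we find that $a_{\ell}$ has a finite positive limit and that
\begin{equation}\label{eq:weakly-small}
  \norm{K*h_{\ell}}_{\sigma}\longrightarrow0\qquad(\ell\to0)\qquad\text{for every }\sigma<s .
\end{equation}

\begin{prop}\label{prop:absorb}
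Let $m^{b}_{0}\in\Cc(B,\Rd)$. There are $\ell_{0},\eta_{0}>0$ such that $h_{\ell}+\eta m^{b}_{0}\in\cO$ whenever $0<\ell\le\ell_{0}$ and $0\le\eta\le\eta_{0}$.
\end{prop}

The point is that $\eta_{0}$ does not depend on $\ell$. This does not follow from the openness of $\cO$, since $\mu$ is unbounded as $\ell\to0$ when $\gamma\ge1$. The proof uses two lemmas. The first one, proved in Appendix~\ref{app:remainder}, bounds the remainder in terms of
\begin{equation*}
  Z:=\norm{F^{-1}}\,\norm F^{1+\theta},\qquad F=D\ph_{t}(0).
\end{equation*}

\begin{lem}\label{lem:remainder}
Let $\ph_{t}$ be the flow of a smooth solution with $E\le4$. Assume that $\norm F\le\Lambda$ on $[0,T]$ and $\int_{0}^{T}Z\,dt\le\Lambda$. Let $h(t)$ be the transport of $h_{\ell}$ by $\ph_{t}$, and $n^{h}$ its remainder at $q=\ph_{t}(0)$. If $\ell\le\ell_{1}$, then on $[0,T]$
\begin{equation*}
  \norm{n^{h}}_{-s}\le C_{1}Z,\qquad\norm{n^{h}}_{-s-\eps}\le o(1)\,Z\quad(\ell\to0)
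\end{equation*}
for each $\eps>0$. Here $\ell_{1}$, $C_{1}$ and the quantity $o(1)$ depend on $\Lambda$, but not on $T$ or on the solution.
\end{lem}

The second lemma identifies the limit of the solutions. The initial velocities tend to zero in $C^{1}$, but the limit is not zero.

\begin{lem}\label{lem:tanh}
Let $\nu:=\sqrt{k/d}$ and $T>0$. As $(\ell,\eta)\to(0,0)$, the solution with initial momentum $h_{\ell}+\eta m^{b}_{0}$ converges in $L^{\infty}([0,T],C^{1})$ to
\begin{equation*}
  \bar u(t,x):=\frac\nu k\tanh(\gamma\nu t)\,\nabla K(x).
\end{equation*}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:uniform} we may assume that $\eta=0$. The solution is then radial with $E=1$, so $q=P=0$ and $\Pi=\tau I/d$. The matrices $F$ and $F^{-1}$ are bounded on $[0,T]$ uniformly in $\ell$. By Lemma~\ref{lem:remainder}, $n$ is bounded in $H^{-s}$ and tends to zero in $H^{-s-\eps}$ for each $\eps>0$. In particular $\tau$ is bounded and $K*n\to0$ in $C^{1}$.

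By Lemma~\ref{lem:virial} we have $T_{I}(j,j)=0$, that is, $s\norm j_{-s-1}^{2}=\gamma\norm j_{-s}^{2}=\gamma\nu^{2}\tau^{2}$. Hence~\eqref{eq:Pi-exact} gives
\begin{equation*}
  \tau'=s\norm m_{-s-1}^{2}-\gamma=\gamma(\nu^{2}\tau^{2}-1)+o(1),\qquad\tau(0)=0 .
\end{equation*}
Thus $\tau\to-\nu^{-1}\tanh(\gamma\nu t)$ uniformly on $[0,T]$, and $K*j=-(\tau/d)\nabla K\to\bar u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
We take $\eta$ so small that $E\le4$. We write $m=h+m^{b}$ for the transports of $h_{\ell}$ and $\eta m^{b}_{0}$, and $\mu^{b}=\int\abs z^{1+\theta}\abs{m^{b}}dx$. By~\eqref{eq:taylor},
\begin{equation}\label{eq:split}
  \norm n_{-s}\le\norm{n^{h}}_{-s}+C\mu^{b}.
\end{equation}

(a) \emph{Choice of constants.} Fix $\eps>0$ so small that every matrix $\Pi$ with $\norm{k\Pi+\nu I}\le2\eps$ is stable, and that the conditions
\begin{equation}\label{eq:regime}
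  r\le\eps,\qquad\norm{L+\nu I}\le\eps
\end{equation}
force $r$, $\mu$, $\mu^{b}$, $\norm F$ and $Z$ to decay at least at the rate $c:=\theta\nu/2$. This is possible by~\eqref{eq:particles} and $F'=LF$.

The flow of $\bar u$ fixes the origin, where its differential is $\lambda(t)I$ with $\lambda(t):=\cosh(\gamma\nu t)^{-1/\gamma}$. It shrinks $\overline B$ to the origin as $t\to\infty$, because $\nabla K\cdot x=2g'(\abs x^{2})\abs x^{2}$. Put
\begin{equation*}
  \Lambda:=2+\int_{0}^{\infty}\lambda(t)^{\theta}dt .
\end{equation*}

(b) \emph{Up to a fixed time.} Let $T$ be large. By Lemma~\ref{lem:tanh}, if $\ell$ and $\eta$ are small enough in terms of $T$, then $\norm F\le2$ on $[0,T]$, $\int_{0}^{T}Z\,dt\le\Lambda-1$, and at time $T$
\begin{equation*}
  r\le\eps/2,\qquad\norm{L+\nu I}\le\eps/4,\qquad Z\le2\lambda(T)^{\theta},\qquad\mu^{b}\le\lambda(T)^{\theta}.
\end{equation*}
For the last inequality note that $\mu^{b}(T)\le C(T)\eta$ by~\eqref{eq:transport}.

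(c) \emph{Beyond this time.} Let $[T,T^{*})$ be the largest interval on which~\eqref{eq:regime} holds. If $2\lambda(T)^{\theta}\le c$, then by (a) the hypotheses of Lemma~\ref{lem:remainder} hold on all of $[0,T^{*})$, with the constant $\Lambda$ above. With~\eqref{eq:split} we obtain
\begin{equation*}
  \norm{n(t)}_{-s}\le C\lambda(T)^{\theta}e^{-c(t-T)},\qquad T\le t<T^{*},
\end{equation*}
where $C$ does not depend on $T$, $\ell$ or $\eta$. In particular $\norm j_{-s}\le2+C$. Now Lemma~\ref{lem:moments} and~\eqref{eq:conjugate} yield
\begin{equation*}
  \norm{k\Pi(t)+\nu I}\le\eps/4+C'\lambda(T)^{\theta},\qquad\norm{L(t)+\nu I}\le\eps/4+C'\lambda(T)^{\theta},
\end{equation*}
with $C'$ independent of $T$. We fix $T$ so large that $C'\lambda(T)^{\theta}\le\eps/4$, and then choose $\ell_{0}$ and $\eta_{0}$ as in (b). Both inequalities in~\eqref{eq:regime} are improved, so $T^{*}=\infty$. Hence $r\to0$, $\mu\to0$, and the limit points of $\Pi$ are stable.
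\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part \textup{(3)}]
Let $m_{0}\in\Cc(B,\Rd)$. By Proposition~\ref{prop:absorb} and scaling, $m_{0}+\eta_{0}^{-1}h_{\ell}\in\cO$ for all $\ell\le\ell_{0}$. Let $\ell\to0$ and use~\eqref{eq:weakly-small}.
\end{proof}

\section{Concentrated data of generic shape}
\label{sec:shape}

In this section $\gamma<1$, so that $\theta=\gamma$. A \emph{profile} is a field $M\in\Cc(B_{1},\Rd)$ with $\int M\,dy=0$ and $\int M\otimes y\,dy=0$.

\begin{defn}
A profile is \emph{non-degenerate} if, for all unit vectors $\xi$ and $e$, the Radon transform $a\mapsto\int_{\xi\cdot y=a}e\cdot M$ does not vanish identically.
\end{defn}

For $d=1$ this only means that $M\ne0$. Theorem~\ref{thm:shape} follows from the next two statements, applied to $M$ and to $-M$, and from the scaling symmetry.

\begin{lem}\label{lem:nondegenerate}
The non-degenerate profiles are open for the $L^{1}$-norm and dense for the $C^{\infty}$-topology among all profiles. If $M$ is non-degenerate, there are $c_{1}>0$, $\delta\in(0,\frac12)$ and a finite set $\mathcal F\subset\Cc(\RR\setminus\{0\})$ such that
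\begin{equation*}
  \max_{f\in\mathcal F}\Big\lvert\int\big(\tilde M\cdot(DG)^{-1}e\big)\,f(\xi\cdot G)\,dy\Big\rvert\ge c_{1}
\end{equation*}
for all unit vectors $\xi,e$, all $\tilde M\in\Cc(B_{1},\Rd)$ with $\norm{\tilde M-M}_{L^{1}}\le\delta$, and all $C^{1}$-maps $G:B_{1}\to\Rd$ with $G(0)=0$ and $\norm{DG-I}\le\delta$.
\end{lem}

\begin{proof}
The Radon transform is continuous, so for each $(\xi,e)$ some $f\in\Cc(\RR\setminus\{0\})$ satisfies $\int(e\cdot M)f(\xi\cdot y)\,dy\ne0$. By compactness of the spheres, finitely many $f$ give a uniform lower bound. This bound survives small changes of $M$ and $G$. Openness is the case $G=\id$.

For the density, choose a finite-dimensional space $V$ of profiles on which the moments of orders $2,\dots,2d+1$ take arbitrary values. The map
\begin{equation*}
  (W,\xi,e)\longmapsto\Big(\int e\cdot(M+W)\,(\xi\cdot y)^{l}\,dy\Big)_{2\le l\le2d+1}\in\RR^{2d}
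\end{equation*}
is a submersion on $V\times S^{d-1}\times S^{d-1}$. Its zero set has dimension $\dim V-2$, so its projection to $V$ is a null set. For $W$ outside this set, $M+W$ is non-degenerate.
\end{proof}

\begin{thm}\label{thm:concentrated}
Let $M$ be a non-degenerate profile, $\delta$ as in Lemma~\ref{lem:nondegenerate}, and $\Lambda>0$. There is $\ell_{0}>0$ with the following property. Let $\ell\le\ell_{0}$ and
\begin{equation*}
  m_{0}(x)=\ell^{-d-1-\gamma}\tilde M(x/\ell),\qquad\tilde M\in\Cc(B_{1},\Rd),\qquad\norm{\tilde M-M}_{L^{1}}\le\delta ,
\end{equation*}
and assume that the moments of $m_{0}$ at the origin satisfy $\abs P+\abs\Pi\le\Lambda$. Then the solution condenses on $\overline{B_{\ell}}$.
\end{thm}

\begin{proof}
Constants may depend on $M$ and $\Lambda$, but not on $\ell$. We have $E\lesssim1$ by~\eqref{eq:taylor}. Write
\begin{equation*}
  \ph_{t}(\ell y)=q+\ell F\,G(y),\qquad y\in B_{1},
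\end{equation*}
so that $G(0)=0$, $DG(0)=I$, and $G=\id$ at $t=0$. Fix $\alpha$ with $\gamma<\alpha<\min(1,2\gamma)$ and put
\begin{equation*}
  Z=\norm{F^{-1}}\norm F^{1+\gamma},\qquad\rho:=\ell\norm F,\qquad b:=\rho^{\alpha-\gamma}.
\end{equation*}
We work on the largest time interval on which $\norm{DG-I}\le\delta$ and $\rho\le1/2$. There $r\le2\rho\le1$. Pairing $m$ with cut-offs of affine fields gives $\norm j_{-s}\lesssim1$, and hence $\norm n_{-s}\lesssim1$.

(a) \emph{The remainder has size $Z$.} By~\eqref{eq:transport},
\begin{equation}\label{eq:rescaled}
  \pair mv=\ell^{-1-\gamma}\int\tilde M\cdot(DG)^{-1}F^{-1}v(q+\ell FG)\,dy .
\end{equation}
Hence $\norm n_{-s}\lesssim\mu\lesssim Z$ and $\mu_{\alpha}\lesssim Zb$. For the converse, choose unit vectors $e',\xi'$ with $\abs{F^{-1}e'}=\norm{F^{-1}}$ and $\abs{F^{t}\xi'}=\norm F$. Put $e=F^{-1}e'/\norm{F^{-1}}$ and $\xi=F^{t}\xi'/\norm F$, and take $f\in\mathcal F$ from Lemma~\ref{lem:nondegenerate}. Let $\chi\in\Cc$ be equal to $1$ on $B_{2}$, and
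\begin{equation*}
  v:=f(\xi'\cdot z/\rho)\,\chi(z/\rho)\,e' .
\end{equation*}
This field vanishes near $q$, and $\norm v_{s}\lesssim\rho^{-1-\gamma}$. By~\eqref{eq:rescaled}, $\abs{\pair nv}=\abs{\pair mv}\ge c_{1}\ell^{-1-\gamma}\norm{F^{-1}}$. Altogether,
\begin{equation}\label{eq:coercive}
  \norm F^{\gamma}\le Z\lesssim\norm n_{-s}\lesssim\min(Z,1).
\end{equation}
So $\rho\lesssim\ell$, which improves one of our two assumptions, and $b\lesssim\ell^{\alpha-\gamma}$. Also, the smallest singular value of $F$ is at least $c\norm F^{1+\gamma}$, whence
\begin{equation}\label{eq:volume}
  \norm F^{d(1+\gamma)}\lesssim\det F\le\norm F^{d}.
\end{equation}

(b) \emph{Differential inequalities.} By~\eqref{eq:K-moments}, a field whose Fourier transform is $O((1+\abs\xi)\hat K)$ belongs to $C^{1,\alpha}$. This applies to $K*j$, and to the fields whose pairings with $n$ are $T_{Q}(j,n)$, $(K*n)(q)$ and $D(K*n)(q)$. By~\eqref{eq:taylor} these three quantities are $O(b)$. So is $\norm n_{-s-1}$, because $H^{s+1}\subset C^{1,\alpha}$. From~\eqref{eq:Pi-exact}, Lemma~\ref{lem:virial} and~\eqref{eq:coercive} we get
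\begin{gather}
  \tau'\le-c_{2}Z^{2}+Cb,\qquad(\log\det F)'=\tr L=k\tau+O(b),\label{eq:tau}\\
  \abs{q'-K_{0}P}+\abs{\Omega'}\lesssim b,\qquad\abs{\Pi'-k[\Omega,\Pi]}\lesssim Z^{2}+b .\label{eq:rest}
\end{gather}
Furthermore $\partial_{t}DG=F^{-1}(Du\circ\ph_{t}-L)F\,DG$. Splitting $u=K*n+K*j$ gives $\norm{Du\circ\ph_{t}-L}\lesssim Z\rho^{\gamma}+\rho^{\alpha}$ on $B_{\ell}$. Therefore
\begin{equation}\label{eq:shape}
  \norm{\partial_{t}DG}\lesssim\ell^{\gamma}(Z^{2}+b).
\end{equation}

(c) \emph{The trace becomes negative.} We know that $\abs\tau\le C_{2}$ for some constant $C_{2}$. Choose $c_{0}>0$ so small that
\begin{equation*}
  c_{2}\,e^{-2(k+1)\gamma/d}>(2C_{2}+1)\,c_{0}.
\end{equation*}
For small $\ell$, our time interval contains $[0,1/c_{0}]$, by~\eqref{eq:shape}. Suppose that $\tau>-c_{0}$ on all of $[0,1/c_{0}]$. Then $\det F\ge e^{-k-1}$ there by~\eqref{eq:tau}, and so $Z\ge e^{-(k+1)\gamma/d}$ by~\eqref{eq:coercive} and~\eqref{eq:volume}. By~\eqref{eq:tau} again, $\tau$ decreases by more than $2C_{2}$, which is impossible. So $\tau(t_{1})\le-c_{0}$ at some time $t_{1}\le1/c_{0}$.

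(d) \emph{It stays negative.} As long as $\tau\le-c_{0}/2$ after $t_{1}$, \eqref{eq:tau} gives $\det F\lesssim e^{-kc_{0}t/4}$ for small $\ell$. By~\eqref{eq:volume}, $\norm F\lesssim e^{-ct}$. Hence $\int b\,dt\lesssim\ell^{\alpha-\gamma}$, and the first inequality in~\eqref{eq:tau} yields
\begin{equation*}
  \tau\le-c_{0}+C\ell^{\alpha-\gamma},\qquad\int Z^{2}dt\lesssim1 .
\end{equation*}
Then $\norm{DG-I}\lesssim\ell^{\gamma}$ by~\eqref{eq:shape}. For small $\ell$ all assumptions are improved, so these bounds hold for all time.

The function $Z$ is bounded, Lipschitz and square integrable, so $Z\to0$. The quantities $r$ and $b$ decay exponentially. By~\eqref{eq:rest}, Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{rem}
Any prescribed moments $P$ and $\Pi$ can be produced by a change of $M$ of size $O(\ell^{\gamma})$ in $L^{1}$, and $\norm{n(0)}_{-s}$ is bounded independently of $\Lambda$. After rescaling the amplitude, we see that for $\gamma<1$ \emph{every} jet is a limit in the energy norm of smooth data which condense. This includes the classical point particle ($\Pi=0$) and the sources ($\tau>0$).
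\end{rem}

\section{Generic growth of Sobolev norms}
\label{sec:generic}

As in~\cite{AS2026}, the argument is based on Baire's theorem. Here the growth is supplied by a small condensing solution placed far away.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We may assume that $\sigma\le2s$. Write~\eqref{eq:EPDiff} as $m_{t}+\ad^{*}_{u}m=0$. An integration by parts gives $\abs{\pair{\ad_{u}^{*}e}{e}}\lesssim\norm{Du}_{\infty}\norm e_{0}^{2}$. In particular $\norm{u}_{2s}=\norm m_{0}$ grows at most exponentially.

Let $m^{1},m^{2},m$ be smooth solutions, and $e:=m-m^{1}-m^{2}$. Then
\begin{equation*}
  e_{t}+\ad^{*}_{u}e=-\ad^{*}_{K*e}(m^{1}+m^{2})-\ad^{*}_{u^{1}}m^{2}-\ad^{*}_{u^{2}}m^{1}.
\end{equation*}
Since $\norm{K*e}_{C^{1}}\lesssim\norm e_{0}$, we obtain
\begin{equation}\label{eq:gronwall}
  \frac d{dt}\norm e_{0}\lesssim\big(\norm u_{s}+\norm{m^{1}}_{1}+\norm{m^{2}}_{1}\big)\norm e_{0}+\norm{\ad^{*}_{u^{1}}m^{2}}_{0}+\norm{\ad^{*}_{u^{2}}m^{1}}_{0}.
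\end{equation}
With $m^{2}=0$, this shows that $u_{0}\mapsto u(t)$ is continuous from $H^{\infty}$ to $H^{2s}$. So the sets
\begin{equation*}
  \mathcal U_{l}:=\{u_{0}\in H^{\infty}:\ \norm{u(t)}_{\sigma}>l\,\omega(t)\text{ for some }t\ge l\},\qquad l\in\mathbb N,
\end{equation*}
are open. It remains to show that they are dense.

Let $u^{1}$ be any smooth solution. Let $u^{2}$ be a solution whose initial momentum is a small positive multiple of a fixed element of $\cO$. By Theorem~\ref{thm:main}(1), $\norm{u^{2}(T)}_{\sigma}>l\,\omega(T)$ for some $T\ge l$. Translate $u^{2}$ by a vector $a$, and let $u$ be the solution with initial velocity $u^{1}_{0}+u^{2}_{0}(\cdot-a)$. As $\abs a\to\infty$, the last two terms in~\eqref{eq:gronwall} tend to zero, boundedly on $[0,T]$. Thus $\norm{e(T)}_{0}\to0$, and
\begin{equation*}
  \norm{u(T)}_{\sigma}^{2}\longrightarrow\norm{u^{1}(T)}_{\sigma}^{2}+\norm{u^{2}(T)}_{\sigma}^{2}>l^{2}\omega(T)^{2}.
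\end{equation*}
So $u_{0}\in\mathcal U_{l}$ for large $\abs a$. The seminorms of $H^{\infty}$ are translation invariant, hence $u_{0}$ is as close to $u_{0}^{1}$ as we wish.
\end{proof}

\section{Conclusions and Outlook}
\label{sec:conclusion}

For $s>1+d/2$ the EPDiff equation has no singularities in finite time. We have shown that singular momenta nevertheless emerge in infinite time from open sets of smooth data, in every dimension, and we have identified the limits. The same inequality $\gamma>0$ is responsible for both facts. It bounds the velocity gradient by the energy, and it fixes the sign of the leading term in the virial identity.

The main open question is whether the data which condense onto finitely many points are dense in the energy norm. Every momentum can be approximated in that norm by finitely many packets of the kind treated in Section~\ref{sec:shape}. We cannot control such packets if they approach each other infinitely often, and they may also form bound states, which would have to be admitted as limits. It would also be interesting to treat closed manifolds, where a sink forces the flow to expand elsewhere, and the critical order $s=1+d/2$, where jets with $\Pi\ne0$ have infinite energy.

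\appendix

\section{Uniform dependence on the initial data}
\label{app:uniform}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
We use right translations to stay near the identity. By Theorem~\ref{thm:BEK}, the geodesic equation in the chart $\ph\mapsto\ph-\id$ reads $\ph''=\Gamma_{\ph}(\ph',\ph')$, where $\Gamma$ is a smooth map into the bounded bilinear operators on $H^{s}$. Choose a ball $\mathcal V$ around the identity on which $\Gamma$ is bounded and Lipschitz. Inversion is continuous on $\mathcal D^{s}$, and composition operators on $H^{s}$ are locally bounded \cite[Proposition~2.6 and Lemma~2.7]{IKT2013}. So we may also assume that the maps $v\mapsto v\circ a^{-1}$, $a\in\mathcal V$, are uniformly bounded on $H^{s}$.

By the Picard--Lindel\"of theorem, there are $t_{0}>0$ and $\delta_{0}\in(0,1)$ with the following property. The geodesics which start within $\delta_{0}$ of the identity, with a velocity of norm at most $E_{0}+1$, stay in $\mathcal V$ up to time $t_{0}$, and they are uniformly Lipschitz functions of their initial data.

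Put $\chi_{t}:=\tilde\ph_{t}\circ\ph_{t}^{-1}$ and
\begin{equation*}
  \Delta(t):=\norm{\chi_{t}-\id}_{s}+\norm{\tilde u(t)\circ\chi_{t}-u(t)}_{s}.
\end{equation*}
Assume that $\Delta(t_{1})\le\delta_{0}$. The curves $a=\ph_{t_{1}+t}\circ\ph_{t_{1}}^{-1}$ and $\tilde a=\tilde\ph_{t_{1}+t}\circ\ph_{t_{1}}^{-1}$ are geodesics, with initial data $(\id,u(t_{1}))$ and $(\chi_{t_{1}},\tilde u(t_{1})\circ\chi_{t_{1}})$. At time $t_{1}+t$,
\begin{equation*}
  \chi-\id=(\tilde a-a)\circ a^{-1},\qquad\tilde u\circ\chi-u=(\tilde a'-a')\circ a^{-1}.
\end{equation*}
Hence $\Delta(t_{1}+t)\le C\Delta(t_{1})$ for $0\le t\le t_{0}$. Iterating, we get $\Delta\lesssim\eta$ on $[0,T]$ if $\eta$ is small. Finally, $\norm{\tilde u\circ\chi-\tilde u}_{C^{1}}\lesssim\norm{\tilde u}_{C^{1,\theta}}\Delta^{\theta}$.
\end{proof}

\section{The remainder of a concentrated momentum}
\label{app:remainder}

\begin{proof}[Proof of Lemma~\ref{lem:remainder}]
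Constants may depend on $\Lambda$. Choose a non-integer $\beta$ with $1+\theta\le\beta\le1+\gamma$ and $\beta>\gamma+\frac12$. Then $H^{s}$ embeds into the H\"older space $C^{\beta}$.

(a) \emph{The flow modulo its affine part.} The map $\psi:=F^{-1}(\ph_{t}-q)$ is the flow of the field
\begin{equation*}
  V(y):=F^{-1}\big(u(q+Fy)-u(q)-LFy\big).
\end{equation*}
We have $V(0)=0$ and $DV(y)=F^{-1}(Du(q+Fy)-L)F$. Since $\norm F\le\Lambda$, it follows that $\norm V_{C^{\beta}(B_{1})}\lesssim Z$. As $\int Z\,dt\le\Lambda$, Gronwall's lemma provides a ball $B_{\rho_{0}}$, depending only on $\Lambda$, on which $\psi$ is bounded in $C^{\beta}$ and the inverse matrix $(D\psi)^{-1}$ is bounded in $C^{\beta-1}$. For $\ell\le\rho_{0}$, formula~\eqref{eq:transport} reads
\begin{equation}\label{eq:h-transport}
  \pair{h(t)}{v}=\int h_{\ell}\cdot(D\psi)^{-1}F^{-1}v(q+F\psi)\,dy .
\end{equation}
So $h(t)$ is supported in a ball of radius $\rho:=C\ell\norm F$ around $q$, and
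\begin{equation*}
  \norm{h(t)}_{L^{1}}\lesssim\ell^{-1-\gamma}\norm{F^{-1}}.
\end{equation*}
We take $\ell_{1}$ so small that $\rho\le1$.

(b) \emph{Higher moments.} Let $\kappa$ be the integer part of $1+\gamma$, and let $v$ be a monomial field in $z$ whose degree lies between $2$ and $\kappa$. We expand $\psi$ at the origin with an error $O(\abs y^{\beta})$, and $(D\psi)^{-1}$ with an error $O(\abs y^{\beta-1})$. Since $\psi(0)=0$ and $v$ vanishes to second order, we find that
\begin{equation*}
  (D\psi)^{-1}F^{-1}v(q+F\psi)=\text{polynomial}+O\big(\norm{F^{-1}}\norm F^{2}\abs y^{\beta+1}\big),
\end{equation*}
where the polynomial has degree less than $\beta+1\le\gamma+2$. It is annihilated by $h_{\ell}$. So~\eqref{eq:h-transport} gives
\begin{equation*}
  \abs{\pair{h(t)}{v}}\lesssim\ell^{\beta-\gamma}\norm{F^{-1}}\norm F^{2}\le\ell^{1/2}\norm{F^{-1}}\norm F^{2}.
\end{equation*}

(c) \emph{The Fourier transform.} We have
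\begin{equation*}
  \abs{\hat n^{h}(\xi)}=\Big\lvert\int\big(e^{-i\xi\cdot z}-1+i\xi\cdot z\big)h(t,x)\,dx\Big\rvert .
\end{equation*}
For $\abs\xi\ge1/\rho$, this is $O(\ell^{-1-\gamma}\norm{F^{-1}}\rho\abs\xi)$. For $\abs\xi\le1/\rho$, Taylor's formula and (b) give
\begin{equation}\label{eq:low}
  \abs{\hat n^{h}(\xi)}\lesssim\ell^{1/2}\norm{F^{-1}}\norm F^{2}(1+\abs\xi)^{\kappa}+\ell^{-1-\gamma}\norm{F^{-1}}(\rho\abs\xi)^{\kappa+1}.
\end{equation}
We square these bounds and integrate them against $\hat K$. Since $2s-d=2(1+\gamma)$ and $\kappa\le1+\gamma<\kappa+1$, the result is
\begin{equation*}
  \norm{n^{h}}_{-s}\lesssim\ell^{-1-\gamma}\norm{F^{-1}}\rho^{1+\gamma}+\ell^{1/2}\norm{F^{-1}}\norm F^{2}(1+\abs{\log\rho})^{1/2}.
\end{equation*}
The first term is $O(Z)$ because $\theta\le\gamma$, and the second one because $\theta<1$. This proves the first estimate.

By~\eqref{eq:low}, and since $\kappa>\gamma$, the function $\hat n^{h}/Z$ tends to zero as $\ell\to0$, uniformly on bounded sets of frequencies. The frequencies $\abs\xi\ge R$ contribute $O(R^{-\eps}Z)$ to $\norm{n^{h}}_{-s-\eps}$, by the first estimate. The second estimate follows.
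\end{proof}

\begin{thebibliography}{99}

\bibitem{AS2026}
T.~Alazard and A.~R. Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.

\bibitem{Arn1966}
V.~I. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.

\bibitem{BBCEK2020}
M.~Bauer, M.~Bruveris, E.~Cismas, J.~Escher and B.~Kolev, \emph{Well-posedness of the EPDiff equation with a pseudo-differential inertia operator}, J. Differential Equations \textbf{269} (2020); arXiv:1911.03238.

\bibitem{BEK2015}
M.~Bauer, J.~Escher and B.~Kolev, \emph{Local and global well-posedness of the fractional order EPDiff equation on $\mathbb R^{d}$}, J. Differential Equations \textbf{258} (2015); arXiv:1411.4081.

\bibitem{BKP2019}
M.~Bauer, B.~Kolev and S.~C. Preston, \emph{Geodesic completeness of the $H^{3/2}$ metric on $\mathrm{Diff}(S^{1})$}, arXiv:1904.12523.

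\bibitem{BPV2023}
M.~Bauer, S.~C. Preston and J.~Valletta, \emph{Liouville comparison theory for breakdown of Euler--Arnold equations}, arXiv:2306.09748.

\bibitem{BPV2025}
M.~Bauer, S.~C. Preston and J.~Valletta, \emph{Breakdown of smooth solutions to the subcritical EPDiff equation}, arXiv:2503.19780.

\bibitem{Frac2026}
\emph{Breakdown of smooth solutions to the subcritical, fractional EPDiff equation}, preprint (2026), arXiv:2612.06552.

\bibitem{CEHJM2016}
C.~J. Cotter, J.~Eldering, D.~D. Holm, H.~O. Jacobs and D.~M. Meier, \emph{Weak dual pairs and jetlet methods for ideal incompressible fluid models in $n\ge2$ dimensions}, J. Nonlinear Sci. \textbf{26} (2016); arXiv:1503.07650.

\bibitem{EM1970}
D.~G. Ebin and J.~E. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{ET2013}
J.~Eckhardt and G.~Teschl, \emph{On the isospectral problem of the dispersionless Camassa--Holm equation}, Adv. Math. \textbf{235} (2013), 469--495.

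\bibitem{FH2001}
O.~B. Fringer and D.~D. Holm, \emph{Integrable vs.\ nonintegrable geodesic soliton behavior}, Phys. D \textbf{150} (2001), 237--263.

\bibitem{Gla1977}
R.~T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. \textbf{18} (1977), 1794--1797.

\bibitem{HM2005}
D.~D. Holm and J.~E. Marsden, \emph{Momentum maps and measure-valued solutions (peakons, filaments and sheets) for the EPDiff equation}, in: The breadth of symplectic and Poisson geometry, Progr. Math. 232, Birkh\"auser, 2005; arXiv:nlin/0312048.

\bibitem{HS2013}
D.~D. Holm and M.~F. Staley, \emph{Interaction dynamics of singular wave fronts}, arXiv:1301.1460.

\bibitem{IKT2013}
H.~Inci, T.~Kappeler and P.~Topalov, \emph{On the regularity of the composition of diffeomorphisms}, Mem. Amer. Math. Soc. \textbf{226} (2013), no.~1062.

\bibitem{LYZ2013}
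D.~Li, X.~Yu and Z.~Zhai, \emph{On the Euler--Poincar\'e equation with non-zero dispersion}, Arch. Ration. Mech. Anal. \textbf{210} (2013); arXiv:1212.4203.

\bibitem{Mol2018}
L.~Molinet, \emph{A Liouville property with application to asymptotic stability for the Camassa--Holm equation}, Arch. Ration. Mech. Anal. \textbf{230} (2018), 185--230.

\bibitem{MM2013}
D.~Mumford and P.~W. Michor, \emph{On Euler's equation and `EPDiff'}, J. Geom. Mech. \textbf{5} (2013), 319--344.

\bibitem{SNDP2013}
S.~Sommer, M.~Nielsen, S.~Darkner and X.~Pennec, \emph{Higher-order momentum distributions and locally affine LDDMM registration}, SIAM J. Imaging Sci. \textbf{6} (2013), 341--367.

\end{thebibliography}

\end{document}
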